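\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}

\title{On the Zero Multiplicity of Linear Recurrence Sequences\\ with Roots of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A non-degenerate linear recurrence sequence (LRS) in characteristic zero has finitely many zeros, and their number is bounded by a function of the order $d$ alone. How fast this function must grow is a long-standing question. The known examples have $O(d^2)$ zeros, while the known upper bounds are superexponential, even when the characteristic roots are confined to $\Q(i)$.

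We show that the growth is polynomial over every fixed number field. More generally, the number of zeros is $O(d^3)$ when the characteristic roots have bounded degree, or lie in a fixed $p$-adic field. For integer LRS with unrestricted roots we obtain the bound $O(d^4 2^d)$, improving on $\exp(O(d^3\log d))$.

The proof applies $p$-adic interpolation at a fixed prime, which is allowed to divide the roots. This sorts the zeros into a small number of sets, each growing like a tower of exponentials. A Vojta inequality of R\'emond then shows that each set has $O(d^2)$ elements.
\end{abstract}

\section{Introduction}

Fix a field of characteristic zero. We study sequences $\langle u_n\rangle_{n\in\Z}$ over this field that obey a recurrence
\[
u_{n+d}=a_{d-1}u_{n+d-1}+\dots+a_0u_n\qquad(a_0\neq0).
\]
These are the \emph{linear recurrence sequences} (LRS). When $d$ is as small as possible we call it the \emph{order}, and we call the roots of $X^d-a_{d-1}X^{d-1}-\dots-a_0$ the \emph{characteristic roots}. A non-zero LRS is \emph{non-degenerate} if no quotient of two different characteristic roots is a root of unity. By the Skolem--Mahler--Lech Theorem, such a sequence has only finitely many \emph{zeros}, meaning indices $n$ with $u_n=0$. Their number is its \emph{zero multiplicity}.

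Deciding whether there is a zero at all is the Skolem Problem, which remains open (see \cite{LOW} for a recent conditional result). Our subject is the companion counting question.

\begin{problem}[The Zero-Multiplicity Problem]\label{prob}
How large can the zero multiplicity of a non-degenerate LRS of order $d$ be? Is it bounded by a polynomial in $d$?
\end{problem}

If the characteristic roots are real, Rolle's theorem gives the bound $2d$. For rational sequences of order three the answer is six \cite{Beukers}. In general, the best lower bound is quadratic in $d$ \cite{BB}.

Upper bounds have come from two sources. The first is Skolem's $p$-adic method. Van der Poorten and Schlickewei \cite{vdPS} used it to prove a bound that is linear in $d$ for roots in a fixed number field. The method needs a prime at which all the roots are units, so their bound also depends on the number of prime ideals dividing the roots. That number is not bounded in terms of $d$.

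The second source is the quantitative Subspace Theorem, with which Schlickewei \cite{Schl} removed the dependence on the primes. Schlickewei and Schmidt \cite{SS} obtained the bound $(2d)^{O(d^3)}D^{O(d^2)}$ for roots in a number field of degree $D$. For integer LRS this is $\exp(O(d^3\log d))$. Bounds valid over all fields of characteristic zero were found in \cite{ESS,Schmidt}. Amoroso and Viada improved them to $\exp(O(d^5\log d))$ for simple roots \cite{AV09} and to $\exp\exp(O(d))$ in general \cite{AV11}. Even the sharpest form of the Subspace Theorem \cite{EF} yields a number of subspaces that is exponential in the dimension, and the arguments above lose such a factor at each step of an induction. To our knowledge, no bound of the form $2^{O(d)}$ was known for integer LRS, nor for LRS with roots in $\Q(i)$.

In this paper we give a positive answer to Problem~\ref{prob} for roots of bounded degree, and a singly exponential bound for all integer LRS.

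\begin{theorem}\label{thm:intro}
There is an absolute constant $c$ such that a non-degenerate LRS of order $d$ has at most
\begin{enumerate}
\item $c\,D2^D d^3$ zeros, if its characteristic roots lie in a number field of degree $D$;
\item $c\,4^{D^2}d^3$ zeros, if each characteristic root has degree at most $D$ over $\Q$;
\item $c\,p^2e^2q\,d^3$ zeros, if it is defined over a finite extension of $\Q_p$ that contains its characteristic roots and has ramification index $e$ and residue field of size $q$;
\item $c\,d^42^d$ zeros, if its terms are rational.
\end{enumerate}
\end{theorem}

Repeated roots are allowed, and nothing is assumed about heights or prime divisors. We do not settle whether Item~4 can be made polynomial.

Our starting point is the algorithm of Bacik, Ouaknine and Worrell for the Bounded Skolem Problem \cite{BOW}. They interpolate an LRS by a $p$-adic analytic function and show from its Mahler series, following \cite{vdPS}, that this function has fewer than $d$ zeros. Hence only a few branches of the tree of residues modulo powers of $p$ can lead to a zero of the LRS. Their prime is chosen to avoid the characteristic roots, and so it depends on the sequence.

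We keep the prime fixed. The LRS then becomes a sum of several analytic functions, weighted by powers $p^{\sigma n}$. There are still few relevant branches, but one branch can now pass through many integer zeros. These zeros must be extremely far apart: each gap is exponential in the previous distance travelled. Gaps of this kind appear in the work of Benedetto, Ghioca, Kurlberg and Tucker on the dynamical Mordell--Lang conjecture \cite{BGKT}.

Such spacing suits the method of Vojta and Faltings \cite{Faltings}, in the explicit form due to R\'emond \cite{Rem02,Rem05}. That method needs only $O(d)$ solutions, provided that each exceeds the last by a doubly exponential factor. Normally this factor is what makes the resulting counts large. Along a tower of exponentials it costs a bounded number of terms.

\section{Preliminaries}

Throughout, $d\geq2$, and $c_0,c_1,c_2$ and all implied constants are absolute.

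\subsection{Exponential polynomials}
The non-zero LRS are exactly the \emph{exponential polynomials}
\[
u(n)=\sum_{i=1}^sP_i(n)\lambda_i^n ,
\]
where the $\lambda_i$ are distinct and non-zero and the $P_i$ are non-zero polynomials. The $\lambda_i$ are the characteristic roots, and the order is $\sum_i(1+\deg P_i)$. By the \emph{coefficients} of $u$ we mean those of the $P_i$. For $I\subseteq\{1,\dots,s\}$ we write $u_I$ for the subsum over $i\in I$.

\subsection{$p$-adic numbers and periods}
Let $\C_p$ be the completed algebraic closure of $\Q_p$, with valuation $v$ normalised by $v(p)=1$ and valuation ring $\mathcal O_p$. Put
\[
\Gamma_p=\{p^\sigma\mu:\ \sigma\in\Z,\ v(\mu-1)\geq2\}.
\]
This is a multiplicative group. It is torsion-free, because $v(\zeta-1)\leq1$ for every root of unity $\zeta\neq1$. A positive integer $M$ is a \emph{period} of $\lambda$ if $\lambda^M\in\Gamma_p$. Multiples of periods are periods.

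\begin{lemma}\label{lem:period}
Let $\lambda\neq0$ lie in a finite extension of $\Q_p$ with ramification index $e$ and residue field of size $q$. If $p^\kappa\geq e$, then $e(q-1)p^{\kappa+1}$ is a period of $\lambda$.
\end{lemma}

\begin{proof}
We have $\lambda^{e(q-1)}=p^\sigma\mu$ with $\sigma\in\Z$ and $v(\mu-1)\geq1/e$. If $v(\mu-1)\geq\rho>0$, then $v(\mu^p-1)\geq\min(p\rho,1+\rho)$ by the binomial theorem. Taking $p$-th powers $\kappa$ times therefore raises the valuation to at least $1$, and one more step raises it to at least $2$.
\end{proof}

\subsection{Interpolation}
The following lemma is the argument of \cite[Section~2.5]{BOW}, adjusted so that it applies to every prime. Bounds of this type go back to \cite{vdPS} and earlier.

\begin{lemma}\label{lem:interp}
Let $F(n)=\sum_iP_i(n)\mu_i^n$ be an exponential polynomial over $\C_p$ of order $t\geq1$, with $v(\mu_i-1)\geq2$ for all $i$. There are $V\in\Q$ and a multiset $Z$ of at most $2t-2$ elements of $\mathcal O_p$ such that
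\[
v(F(n))=V+\sum_{z\in Z}v(n-z)\qquad\text{for all }n\in\Z .
\]
\end{lemma}

\begin{proof}
The function $F$ extends to a power series convergent on $\mathcal O_p$. Its Mahler expansion is $\sum_k\beta_k\binom xk$, where $\beta_k=(\nabla^kF)(0)$ and $(\nabla F)(x)=F(x+1)-F(x)$. The operator $\prod_i(\nabla-(\mu_i-1))^{1+\deg P_i}$ annihilates $F$. Hence $\gamma_k=\beta_k/p^{2k}$ satisfies a monic recurrence of order $t$ with coefficients in $\mathcal O_p$. It follows that $v(\gamma_k)\geq g$ for all $k$, where $g=\min_{k<t}v(\gamma_k)$ is finite.

Put $V=\min_kv(\beta_k/k!)$, so that $V\leq g+2t-2$. For $k\geq2t-1$ we have $v(\beta_k/k!)\geq g+2k-(k-1)>V$. So the last index $r$ at which the minimum is attained is at most $2t-2$. Each $k!\binom xk$ is a monic integer polynomial of degree $k$. Thus $F$, divided by a constant of valuation $V$, reduces to a polynomial of degree $r$ over the residue field. By the Weierstrass Preparation Theorem, $F$ is the product of such a constant, a monic polynomial of degree $r$ with roots in $\mathcal O_p$, and a series that takes unit values on $\mathcal O_p$.
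\end{proof}

\subsection{Heights and polynomial systems}
We write $h$ for the absolute logarithmic Weil height, both on $\Qbar$ and on projective space. Let $T\subset\PP^{k-1}$ be the torus of points with non-zero coordinates, under coordinatewise multiplication. For $y,y'\in T(\Qbar)$ and positive integers $a$,
\begin{equation}\label{eq:height}
h(yy')\leq h(y)+h(y'),\qquad h(y^a)=a\,h(y),\qquad h(y^{-1})\leq(k-1)h(y).
\end{equation}
We also use three standard facts.
\begin{enumerate}
\item[(F1)] If $Y\subseteq\mathbb A^N$ is defined by equations of degree at most $\delta$, the degrees of its irreducible components sum to at most $\delta^N$. The components of an intersection of two irreducible varieties have total degree at most the product of the two degrees \cite{Heintz}.
\item[(F2)] Suppose that the equations have integer coefficients of absolute value at most $A$. Then the coordinates of an isolated point of $Y$ generate a field of degree at most $\delta^N$, and have height at most $(2\delta)^{O(N)}\log(2A)$ \cite[Section~2]{KPS}.
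\item[(F3)] A non-zero algebraic number of degree at most $\Delta$ that is not a root of unity has height $\Omega(\Delta^{-2})$ \cite{Dob}.
\end{enumerate}

\subsection{Vojta's inequality}
Let $k\geq3$ and $m\geq2$, and let $X\subset\PP^{k-1}$ be the hyperplane on which the coordinates sum to zero. For a tuple $a=(a_1,\dots,a_m)$ of positive integers, define
\[
\phi_a:T^m\to T^{m-1},\qquad \phi_a(y_1,\dots,y_m)=\bigl(y_l^{a_l}y_{l+1}^{-a_{l+1}}\bigr)_{1\leq l<m}.
\]
We write $\phi$ for this map when all $a_l=1$. Let $\mathcal X\subset X^m\times(\PP^{k-1})^{m-1}$ be the closure of the graph of $\phi_a$ over $(X\cap T)^m$. Let $\mathcal L$ be the pull-back to $\mathcal X$ of $\mathcal O(1,\dots,1)$ on $(\PP^{k-1})^{m-1}$. Given a product $Y=Y_1\times\dots\times Y_m$ of irreducible subvarieties of $X$ that meet $T$, let $\mathcal Y\subseteq\mathcal X$ be the closure of the graph over $Y\cap T^m$, and put $\deg_aY=(\mathcal L^{\dim Y}\cdot\mathcal Y)$.

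\begin{theorem}[R\'emond]\label{thm:remond}
There is a constant $c_0\geq1$ with the following property. Let $C\geq\exp\exp((km)^{c_0})$ and $y_1,\dots,y_m\in(X\cap T)(\Qbar)$. Suppose that $h(y_l)\geq C$ for all $l$, that $a_l\geq Ca_{l+1}$ for all $l<m$, and that
\begin{equation}\label{eq:big}
\deg_aY\geq\prod_la_l^{\dim Y_l}
\end{equation}
for every product $Y$ as above that contains $(y_1,\dots,y_m)$. Then
\[
\sum_{l=1}^ma_l\,h(y_l)\leq C\sum_{l=1}^{m-1}h\bigl(y_l^{a_l}y_{l+1}^{-a_{l+1}}\bigr).
\]
\end{theorem}

This is a special case, with weakened constants, of the generalised Vojta inequality \cite[Th\'eor\`eme~1.2]{Rem05}; see also \cite{Dill}. To match the data there, take $\mathcal N_a=\mathcal O(a_1,\dots,a_m)$, the nef bundle $\mathcal L$, and the very ample bundle $\mathcal P=\mathcal N_a\otimes\mathcal L$. After clearing denominators, the coordinates of $\mathcal P$ are monomials of multidegree $(k+1)a$. The bundle $\mathcal P\otimes\mathcal L^{-1}=\mathcal N_a$ is generated by $k^m$ monomials of multidegree $a$. Thus $t_1=k+1$, $t_2=1$ and $\theta=1$, and R\'emond's constants are at most $\exp\exp((km)^{O(1)})$.

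Condition \eqref{eq:big} is checked by a homogeneity argument familiar from \cite{Faltings,Rem02}. We include a proof.

\begin{lemma}\label{lem:homog}
If $\phi$ is generically finite on $Y\cap T^m$, then \eqref{eq:big} holds for every $a$.
\end{lemma}

\begin{proof}
Let $n=\dim Y$, which we may assume positive. The map $\phi$ is given by characters, namely the ratios of coordinates in each factor of $T^{m-1}$. Choose $n$ of these that are algebraically independent on $Y$. They define a homomorphism $\psi:T^m\to\mathbb G_{\mathrm m}^n$ whose degree on $Y$ is at least $1$. Let $[a]$ denote the map $(y_l)_l\mapsto(y_l^{a_l})_l$.

By \cite[Theorem~1.1]{ST}, the degree of $\psi$ on $Y$ is $\sum_\tau\operatorname{mult}(\tau)\,|\det(\psi|_\tau)|$. The sum is over the maximal cones $\tau$ of the tropicalisation of $Y$ whose image contains a fixed general vector, and determinants are taken with respect to integer lattices. We may take these cones to be products $\tau_1\times\dots\times\tau_m$ with $\dim\tau_l=\dim Y_l$. Then $[a]$ maps each cone onto itself, with determinant $\prod_la_l^{\dim Y_l}$. So the degree of $\psi\circ[a]$ on $Y$ is at least this product.

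A general fibre of $\psi\circ[a]$ consists of isolated points in the intersection of $\mathcal Y$ with $n$ divisors. Each divisor is the pull-back of a hyperplane in one factor of $(\PP^{k-1})^{m-1}$. The corresponding classes are base-point-free, and $\mathcal L$ is the sum of the hyperplane classes of all the factors. Hence there are at most $\deg_aY$ such points \cite[Section~12.2]{Fulton}.
\end{proof}

\section{Counting the Zeros}

This section proves the following result, from which Theorem~\ref{thm:intro} will follow by estimating a period.

\begin{theorem}\label{thm:main}
Let $u$ be an exponential polynomial over $\C_p$ of order at most $d$, and let $M$ be a common period of its characteristic roots. Then each residue class modulo $M$ either consists entirely of zeros of $u$ or contains $O(d^3)$ of them.
\end{theorem}

\subsection{Informal outline of the proof}
Restricting to a residue class puts the roots in $\Gamma_p$. We then take three steps.
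\begin{enumerate}
\item Group the terms of $u$ by the valuation of their roots. At a given $n$, one group is expected to dominate $p$-adically. If $u(n)=0$, this group must be unusually small, so $n$ is very close to one of its few $p$-adic zeros. This covers the zeros of $u$ by $4d$ sets with tower-like growth.
\item Given $\Omega(d^2)$ zeros in one such set, replace $u$ by a sequence that vanishes on a run of $3d+1$ of them and whose coefficients are tiny compared with that run.
\item Apply Theorem~\ref{thm:remond} to the run. It produces a single proper subsum that vanishes at most points of the run. Repeating this leads to a sum with one term, which cannot vanish.
\end{enumerate}
In Step 3 it matters that the subsum is the same for most of the zeros. Sorting the zeros by their vanishing subsums would cost a factor $2^d$.

\subsection{Proofs of the bounds}

\begin{definition}
A set of integers is \emph{$d$-sparse} if it is empty or has the form $\{n_0+\varepsilon x_1,n_0+\varepsilon x_2,\dots\}$, where $\varepsilon=\pm1$, $x_1=0$ and $x_{j+1}-x_j\geq2^{x_j/(2d)}$ for all $j$.
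\end{definition}

Subsets of $d$-sparse sets are $d$-sparse.

\begin{lemma}\label{lem:growth}
In a $d$-sparse set, $x_j\geq16d^2$ and $\sqrt{x_{j+1}}\geq2^{\sqrt{x_j}}$ for all $j>12d$.
\end{lemma}

\begin{proof}
The interval $[2di,2d(i+1))$ contains at most $2d/2^i+1$ of the $x_j$. Summing over $0\leq i<8d$ shows that at most $12d$ of them are below $16d^2$. For $x\geq16d^2$ we have $x/(2d)\geq2\sqrt x$.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $u$ be a non-zero exponential polynomial over $\C_p$ of order at most $d$, with roots in $\Gamma_p$. Then its zeros are covered by $4d$ sets that are $d$-sparse.
\end{proposition}

\begin{proof}
Collecting roots of equal valuation gives $u(n)=\sum_\sigma p^{\sigma n}F_\sigma(n)$. Here $\sigma$ runs over a finite set of integers, each $F_\sigma$ satisfies the hypothesis of Lemma~\ref{lem:interp}, and the orders $t_\sigma$ of the $F_\sigma$ sum to at most $d$. Let $V_\sigma$ and $Z_\sigma$ be given by that lemma, and put $\ell_\sigma(x)=\sigma x+V_\sigma$. Then
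\begin{equation}\label{eq:val}
v\bigl(p^{\sigma n}F_\sigma(n)\bigr)=\ell_\sigma(n)+\sum_{z\in Z_\sigma}v(n-z)\geq\ell_\sigma(n).
\end{equation}
If only one $\sigma$ occurs, the zeros lie in $Z_\sigma$ and we cover them by singletons. So assume that at least two occur.

Let $J_\sigma$ be the set of $x\in\R$ at which $\ell_\sigma(x)$ is the least of these affine functions. The $J_\sigma$ are closed intervals that cover $\R$, and none is all of $\R$. Let $n\in J_\sigma$ be a zero of $u$, and let $\theta$ be an endpoint of $J_\sigma$ nearest to $n$. For $\sigma'\neq\sigma$, the function $\ell_{\sigma'}-\ell_\sigma$ is non-negative on $J_\sigma$ and has slope at least $1$ in absolute value. Hence $\ell_{\sigma'}(n)\geq\ell_\sigma(n)+|n-\theta|$.

Since $u(n)=0$, the term indexed by $\sigma$ is minus the sum of the others. By \eqref{eq:val},
\[
\sum_{z\in Z_\sigma}v(n-z)\geq|n-\theta| .
\]
So for some $z\in Z_\sigma\cup\{0\}$ the zero $n$ belongs to
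\[
S(\sigma,\theta,z)=\bigl\{n\in\Z\cap J_\sigma:\ v(n-z)\geq|n-\theta|/(2d)\bigr\}.
\]
(The choice $z=0$ covers the case of empty $Z_\sigma$.) There are at most $\sum_\sigma2(2t_\sigma-1)\leq4d$ such sets.

The elements of $S(\sigma,\theta,z)$ lie on one side of $\theta$. List them as $n_1,n_2,\dots$ by increasing distance from $\theta$, and put $x_j=|n_j-n_1|\leq|n_j-\theta|$. Both $n_j-z$ and $n_{j+1}-z$ have valuation at least $x_j/(2d)$. The same is then true of the non-zero integer $n_{j+1}-n_j$, which gives $x_{j+1}-x_j\geq2^{x_j/(2d)}$.
\end{proof}

It remains to bound the size of a sparse set of zeros. This part of the proof makes no use of $p$. Call an exponential polynomial over $\Qbar$ \emph{$R$-reduced}, for $R\geq1$, if its coefficients have height at most $R$ and every quotient of two different roots has height at least $1/R$.

\begin{lemma}\label{lem:special}
There is a constant $c_1$ with the following property. Let $u$ be a non-degenerate exponential polynomial of order at most $d$ in characteristic zero. Let $j_0$ and $r$ be positive integers, and let $0\leq x_1<x_2<\cdots$ be at least $j_0+(2d+1)r$ zeros of $u$, with $x_{j_0}\geq d$. Then for some $j\geq j_0$ there is a non-zero $x_j^{c_1d}$-reduced exponential polynomial of order at most $d$ that vanishes at $x_{j+1},\dots,x_{j+r}$.
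\end{lemma}

\begin{proof}
Regard the roots and coefficients of $u$ as a point $\xi$ of $\mathbb A^N$, where $N\leq2d$. Vanishing at $x_l$ is an equation on $\mathbb A^N$ of degree $x_l+1$ with integer coefficients. Let $W_j$ be the variety defined by the first $j$ of these equations.

The local dimension of $W_j$ at $\xi$ is non-increasing in $j$ and lies between $0$ and $2d$. So for some $j\geq j_0$ it is the same for $W_j$ and $W_{j+r}$. Let $V$ be a component of $W_{j+r}$ through $\xi$ of this dimension. Then $V$ is also a component of $W_j$, and it is defined over $\Qbar$. Any point of $V$ gives a sequence vanishing at $x_{j+1},\dots,x_{j+r}$. We look for such a point of small degree and height.

Put $\delta=x_j+1$ and $\Delta=\delta^{2d}$. Let $G$ be the polynomial on $\mathbb A^N$ that is the product of the roots $\lambda_i$, the leading coefficients of the $P_i$, and the differences $\lambda_i^n-\lambda_{i'}^n$ for $i<i'$ and $1\leq n\leq2\Delta^2$. Then $\deg G\leq\Delta^{O(1)}$. Since $G(\xi)\neq0$, it does not vanish identically on $V$.

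If $\dim V>0$, choose a coordinate $t$ that is non-constant on $V$. It omits at most $\deg V\leq\Delta$ values on $V$, as one sees by cutting $V$ down to a curve with general hyperplanes. For any other value $b$, choose a component $V'$ of $V\cap\{t=b\}$; it has codimension one in $V$. Two things can go wrong.
\begin{itemize}
\item If $G$ vanishes on $V'$, then $V'$ is a component of $V\cap\{G=0\}$.
\item If $V'$ is not a component of $W_j\cap\{t=b\}$, then it lies in a second component $V''$ of $W_j$, and so it is a component of $V\cap V''$.
\end{itemize}
By (F1), these cases arise for at most $\Delta\deg G+\Delta^2$ values of $b$. Hence some integer $0\leq b\leq\Delta^{O(1)}$ avoids them all. Replace $W_j$ by $W_j\cap\{t=b\}$ and $V$ by $V'$. The equations still have degree at most $\delta$, so we may repeat the step with the same bounds.

We arrive at a point $\xi'$ of the original $V$ with $G(\xi')\neq0$. It is an isolated solution of a system of degree at most $\delta$ with integer coefficients of size $\Delta^{O(1)}$. By (F2), its coordinates have height $x_j^{O(d)}$ and generate a field of degree at most $\Delta$. A root of unity in that field has order at most $2\Delta^2$. Since $G(\xi')\neq0$, the point $\xi'$ therefore defines a non-degenerate exponential polynomial. By (F3), the quotients of its roots have height at least $x_j^{-O(d)}$.
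\end{proof}

From now on put $C=\exp\exp((3d^2)^{c_0})$. Note that $C\geq16d^2$.

\begin{proposition}\label{prop:vojta}
A non-zero $R$-reduced exponential polynomial $w$ of order at most $d$ cannot have $3d+1$ zeros $x_1<x_2<\cdots$ with $x_1\geq(CR)^6$ and $x_{l+1}\geq Cx_l$ for all $l$.
\end{proposition}

\begin{proof}
Suppose that it does, and write $w(n)=\sum_iP_i(n)\lambda_i^n$. Discard the zeros at which some $P_i$ vanishes. At least $2d+1$ remain. Choose a smallest non-empty set $I$ such that $w_I$ vanishes at $2|I|+1$ of the remaining zeros; the set of all indices has this property. Put $k=|I|$ and $m=2k+1$, and rename those zeros $x_1<\dots<x_m$. A single term does not vanish at them, so $k\geq2$.

\emph{Heights.} Consider the following points of $T\subset\PP^{k-1}$:
\[
\lambda=(\lambda_i)_{i\in I},\qquad \pi_l=(P_i(x_l))_{i\in I},\qquad y_l=\pi_l\lambda^{x_l}.
\]
Each $y_l$ lies on the hyperplane $X$. We have $h(\lambda)\geq1/R$ and $h(\pi_l)\leq d(R+1+\log x_l)\leq3d\sqrt{x_l}$. Since $C\geq16d^2$ and $\sqrt{x_l}\geq(CR)^3$, it follows that
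\begin{equation}\label{eq:small}
k\,h(\pi_l)\leq\frac{x_l}{4CR}.
\end{equation}
By \eqref{eq:height},
\begin{equation}\label{eq:large}
h(y_l)\geq x_lh(\lambda)-k\,h(\pi_l)\geq\frac{x_l}{2R}\geq C .
\end{equation}
For $k=2$ the only point of $X$ is $(1:-1)$, which has height $0$. Hence $k\geq3$.

Put $A=x_1\cdots x_m$ and $a_l=A/x_l$. Then $a_l\geq Ca_{l+1}$. The powers of $\lambda$ cancel in
\[
y_l^{a_l}y_{l+1}^{-a_{l+1}}=\pi_l^{a_l}\pi_{l+1}^{-a_{l+1}} .
\]
So \eqref{eq:height}, \eqref{eq:small} and \eqref{eq:large} give
\[
C\sum_{l<m}h\bigl(y_l^{a_l}y_{l+1}^{-a_{l+1}}\bigr)\leq C\sum_lk\,a_lh(\pi_l)\leq\frac{mA}{4R}<\frac{mA}{2R}\leq\sum_la_lh(y_l).
\]
The conclusion of Theorem~\ref{thm:remond} thus fails. As $km\leq3d^2$, the only hypothesis that can fail is \eqref{eq:big}. By Lemma~\ref{lem:homog}, there is a product $Y=Y_1\times\dots\times Y_m$ with $y_l\in Y_l\subseteq X$ on which $\phi$ is not generically finite.

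\emph{A common subsum.} We adapt the usual tangent-space argument for difference maps (compare \cite{Faltings}). For a smooth point $z$ of $Y_l\cap T$, let $E_l(z)$ be the tangent space of $Y_l$ at $z$, translated into $\operatorname{Lie}T=\Qbar^{\,k}/\langle(1,\dots,1)\rangle$. The kernel of the differential of $\phi|_Y$ at a smooth point $(z_1,\dots,z_m)$ is the diagonal copy of $\bigcap_lE_l(z_l)$. This intersection is therefore non-zero for every choice of smooth points.

Start with $U_0=\operatorname{Lie}T$ and choose $z_1,z_2,\dots$ in turn, putting $U_l=U_{l-1}\cap E_l(z_l)$. Whenever possible, choose $z_l$ so that $U_l\neq U_{l-1}$. Since $\dim U_0=k-1$ and $U_m\neq0$, this is possible for at most $k-2$ indices $l$. Take a non-zero vector in $U_m$, represented by $(\omega_i)_{i\in I}$. The $\omega_i$ are not all equal.

For each of the other indices $l$, of which there are at least $k+3$, this vector lies in $E_l(z)$ for every smooth $z$. Write $X_i$ for the homogeneous coordinates. The derivation $\sum_i\omega_iX_i\,\partial/\partial X_i$ then preserves the homogeneous ideal of $Y_l$. That ideal contains $\sum_iX_i$, so it contains $\sum_i\omega_i^nX_i$ for all $n\geq0$. Fix $i_0\in I$ and let $J=\{i\in I:\omega_i=\omega_{i_0}\}$. This is a non-empty proper subset of $I$ that does not depend on $l$. By Vandermonde's determinant, the ideal contains $\sum_{i\in J}X_i$. Evaluating at $y_l$ gives $w_J(x_l)=0$.

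Thus $w_J$ and $w_{I\setminus J}$ both vanish at $k+3$ of the $x_l$. One of $J$ and $I\setminus J$ has at most $k/2$ elements, and this contradicts the choice of $I$.
\end{proof}

\begin{corollary}\label{cor:sparse}
A $d$-sparse set of zeros of a non-degenerate exponential polynomial of order at most $d$, over any field of characteristic zero, has $O(d^2)$ elements.
\end{corollary}

\begin{proof}
Replacing $u(n)$ by $u(n_0+\varepsilon n)$, we may assume that the zeros are $0=x_1<x_2<\cdots$. By Lemma~\ref{lem:growth} there is a constant $c_2$ such that, for all $j\geq j_0:=12d+c_2$,
\[
x_j\geq C\qquad\text{and}\qquad x_{j+1}\geq4^{\sqrt{x_j}}\geq x_j^{6(c_1d+1)} .
\]
Indeed, a bounded number of exponentiations takes $4d$ beyond $C$. Once $x_j\geq C$ we have $d\leq\log x_j$, so the last inequality holds as soon as $x_j$ exceeds an absolute constant.

Suppose that there are at least $j_0+(2d+1)(3d+1)$ zeros. Lemma~\ref{lem:special}, with $r=3d+1$, gives an index $j\geq j_0$ and an $R$-reduced sequence, with $R=x_j^{c_1d}$, that vanishes at $x_{j+1},\dots,x_{j+3d+1}$. We have $x_{j+1}\geq(CR)^6$, and $x_{l+1}\geq x_l^2\geq Cx_l$ for $l>j$. This contradicts Proposition~\ref{prop:vojta}.
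\end{proof}

We can now assemble the main results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a residue $b$. If the sequence $n\mapsto u(Mn+b)$ is not identically zero, it is an exponential polynomial of order at most $d$ with roots in $\Gamma_p$. It is non-degenerate because $\Gamma_p$ is torsion-free. By Proposition~\ref{prop:cover} its zeros lie in $4d$ sparse sets, and by Corollary~\ref{cor:sparse} each of these contains $O(d^2)$ zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
A sequence of order one has no zeros, so let $d\geq2$. For a non-degenerate LRS the powers $\lambda_i^M$ are distinct, so no residue class consists of zeros. The zero multiplicity is therefore $O(Md^3)$, and it remains to bound $M$ using Lemma~\ref{lem:period}.

In Item~3 there is a common period $M\leq p^2e^2q$. In the other items, embed the field generated by the roots and coefficients in $\C_2$. We use the inequality $e2^f\leq2^{ef}$, valid for positive integers $e$ and $f$.

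In Item~1 the roots lie in one extension of $\Q_2$, with ramification index $e$ and residue degree $f$ satisfying $ef\leq D$. This gives $M\leq4e^22^f\leq4D2^D$.

In Item~2, let $2^\kappa$ be the least power of two that is at least $D$. We may take $M=2^{\kappa+1}D!\prod_{f\leq D}(2^f-1)\leq4\cdot4^{D^2}$.

In Item~4 the characteristic polynomial is rational. Let its irreducible factors over $\Q_2$ define fields with invariants $e_j$ and $f_j$, so that $\sum_je_jf_j\leq d$. Let $2^\kappa$ be the least power of two that is at least $d$. We may take $M=2^{\kappa+1}\prod_je_j(2^{f_j}-1)\leq4d\,2^d$.
\end{proof}

The last estimate for $M$ does not use non-degeneracy, so Theorem~\ref{thm:main} also gives a quantitative Skolem--Mahler--Lech Theorem.

\begin{corollary}
The zero set of a rational LRS of order $d$ is the union of some residue classes modulo an integer $M\leq d\,2^{d+2}$ and a set of $O(d^42^d)$ further integers.
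\end{corollary}

\subsection{An example}
The following sequence illustrates Proposition~\ref{prop:cover}, and shows why a second step is needed. Let
\[
u_{n+3}=4u_{n+2}-5u_{n+1}+2u_n,\qquad u_0=-2058,\quad u_1=-2056,\quad u_2=-2053 .
\]
Then $u_n=(n-2059)+2^n$. Take $p=2$, which divides a characteristic root, and $M=1$. In the notation of the proposition,
\[
F_0(n)=n-2059,\qquad F_1(n)=1,\qquad J_0=[0,\infty),\qquad Z_0=\{2059\}.
\]
A zero must satisfy $v(n-2059)=n$. Exactly four integers do so:
\[
\begin{array}{c|rrrr}
n&0&1&3&11\\\hline
n-2059&-2059&-2058&-2056&-2048\\
v(n-2059)&0&1&3&11\\
u_n&-2058&-2056&-2048&0
\end{array}
\]
They are the first terms of the sequence $x_{j+1}=x_j+2^{x_j}$, whose next term is $2059$. Replacing $2059$ by a later term gives integer LRS of order three with arbitrarily many such candidates. Comparing valuations therefore cannot bound the length of a branch. The bound on the number of true zeros along it comes from Corollary~\ref{cor:sparse}.

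\section{Conclusion}
We have shown that the zero multiplicity of an LRS of order $d$ is $O(d^3)$ when its characteristic roots have bounded degree, and $O(d^42^d)$ when its terms are rational. Since $d-1$ zeros can always be prescribed, the true exponent in the first case lies between one and three. In the second case the only exponential factor is the number $M$ of residue classes, and a polynomial bound for all integer LRS would follow if only polynomially many classes could contain a zero. Our argument limits the number of zeros but not their size, so it does not decide the Skolem Problem.

\end{document}
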